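\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Orb}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[The Liv\v{s}ic theorem in center dimension one]{The Liv\v{s}ic Theorem for Partially Hyperbolic Diffeomorphisms with One-Dimensional Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Liv\v{s}ic theorem for every transitive, accessible, partially hyperbolic diffeomorphism with one-dimensional center: a H\"older function whose integral vanishes for all invariant measures is a coboundary. If the diffeomorphism has one hyperbolic periodic orbit, then such orbits are dense, and it is enough to test the function on them. If it has none and is of class $C^{1+\alpha}$, then it is an isometry along the center.
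\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a diffeomorphism of a closed connected Riemannian manifold $M$. A function $\varphi:M\to\R$ is a \emph{coboundary} if the cohomological equation
\begin{equation}\label{coh}
\varphi=\psi\circ f-\psi
\end{equation}
has a continuous solution $\psi$. There are two evident necessary conditions. We say that $\varphi$ has
\begin{itemize}
\item \emph{zero periodic data} if its sum over every periodic orbit vanishes;
\item \emph{zero averages} if $\int\varphi\,d\mu=0$ for every $f$-invariant probability measure $\mu$.
\end{itemize}
Liv\v{s}ic \cite{Liv} proved that over a transitive Anosov diffeomorphism, a H\"older function with zero periodic data is a coboundary. His theorem converts information on closed orbits into a global structure, and many rigidity results rest on it.

We are concerned with the corresponding problem for partially hyperbolic diffeomorphisms: are the necessary conditions above still sufficient? Two examples show what can be expected. First, let $f$ be the product of a hyperbolic toral automorphism and a Liouville rotation of the circle. There are smooth functions of the circle coordinate with mean zero and unbounded Birkhoff sums. They have zero averages and are not coboundaries. This $f$ is transitive, but it is not \emph{accessible}, that is, not every pair of points can be joined by a path made of stable and unstable segments. Second, the time-$t$ map of the geodesic flow of a closed negatively curved manifold is transitive and accessible for $t\neq0$, but for most $t$ it has no periodic orbit. So one should assume accessibility, and one must in general test $\varphi$ on invariant measures.

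We solve the problem when the center bundle $E^c$ has dimension one. See Section~\ref{prelim} for the definitions.

\begin{thm}\label{main}
Let $f$ be a transitive, accessible, partially hyperbolic $C^1$ diffeomorphism with $\dim E^c=1$. Then a H\"older function $\varphi:M\to\R$ is a coboundary if and only if it has zero averages.
\end{thm}

By a theorem of Wilkinson \cite[Theorem A.II]{Wil}, the solution $\psi$ is then H\"older. We do not assume that $f$ preserves a volume, that $E^c$ is integrable or orientable, or that the strong foliations are minimal. In particular, Theorem~\ref{main} applies to all transitive, accessible, partially hyperbolic diffeomorphisms of $3$-manifolds.

A single hyperbolic periodic orbit is enough to recover Liv\v{s}ic's theorem in its original form.

\begin{thm}\label{per}
Let $f$ be as in Theorem~\ref{main}, and suppose that $f$ has a hyperbolic periodic orbit. Then
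\begin{itemize}
\item $M$ is a homoclinic class, so that hyperbolic periodic points are dense;
\item a H\"older function whose sum over every hyperbolic periodic orbit vanishes is a coboundary.
\end{itemize}
\end{thm}

The remaining diffeomorphisms resemble the second example above.

\begin{thm}\label{iso}
Let $f$ be as in Theorem~\ref{main} and of class $C^{1+\alpha}$, $\alpha>0$. If $f$ has no hyperbolic periodic orbit, then $Df|_{E^c}$ is an isometry for some H\"older continuous norm on $E^c$.
\end{thm}

Thus in class $C^{1+\alpha}$, either periodic data detect coboundaries or $f$ is a center isometry. In Section~\ref{proofs} we give three applications, including the Liv\v{s}ic--Sinai criterion for an invariant volume.

\subsection{Historical remarks and open questions}

Veech \cite{Ve} proved that for an ergodic toral automorphism, a sufficiently smooth function with zero periodic data is a coboundary. For nonlinear partially hyperbolic systems, Katok and Kononenko \cite{KK} replaced periodic orbits by a different obstruction, the periodic cycle functionals, which are attached to loops of stable and unstable segments. They showed that this obstruction is complete for locally accessible systems. Wilkinson \cite{Wil}, using work of Avila, Santamaria and Viana \cite{ASV}, extended this to all accessible systems: a H\"older function is cohomologous to a constant if and only if all its periodic cycle functionals vanish. These functionals are invariant distributions given by infinite series, and those results do not say whether invariant measures can detect them. Theorem~\ref{main} says that they can.

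One case of Theorem~\ref{per} can be deduced from known results. Suppose that $f$ is $C^2$ and preserves a volume with non-zero center exponent. For $\varphi$ with zero periodic data, the non-uniform Liv\v{s}ic theorem of Katok and Mendoza \cite[Supplement]{KH} gives a measurable solution of \eqref{coh}, and \cite[Theorem A.III]{Wil} makes it continuous. This argument is not available when $f$ is dissipative or only $C^1$, or when the exponent vanishes.

The strong foliations of systems with one-dimensional center have been studied by Bonatti, D\'iaz and Ures \cite{BDU}, Pujals and Sambarino \cite{PS}, and more recently by Avila, Crovisier and Wilkinson \cite{ACW} and Crovisier and Potrie \cite{CP}. Two ideas from this line of work appear below. Lemma~\ref{cross} is a weak form of the $s$-transversality of \cite{ACW}. Lemma~\ref{grow} is a topological relative of the center expansion property SH of \cite{PS}, which is obtained in \cite{CP} after $C^1$ perturbation. We cannot perturb $f$, and we use accessibility and transitivity instead.

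Theorem~\ref{iso} may be compared with the dichotomy of \cite{RRTU} for accessible systems with compact center leaves on $3$-manifolds, and with the results of \cite{RRU07,FU} on systems without periodic points. Bonatti and Zhang \cite{BZ} constructed invariant center metrics under the assumption that the center is topologically neutral. By their classification, in dimension three the maps of Theorem~\ref{iso} are, up to finite lifts, iterates and topological conjugacy, rotation extensions of Anosov automorphisms or time-one maps of topological Anosov flows.

We do not know whether Theorem~\ref{main} holds when $\dim E^c\ge2$. Propositions~\ref{bounded} and~\ref{saddle} are valid in every center dimension, but Sections~\ref{sec:min} and~\ref{sec:nonmin} rely on the intermediate value theorem. We also do not know whether Theorem~\ref{per} extends to arbitrary H\"older matrix cocycles.

\subsection{Organization and outline of the argument}

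Section~\ref{prelim} contains the preliminaries. In Section~\ref{sec:bounded}, we use holonomies and accessibility to show that $\varphi$ is a coboundary as soon as its Birkhoff sums are bounded along the visits of one dense orbit to one open set.

In Section~\ref{sec:min}, we treat the case where the unstable foliation has no proper closed invariant saturated subset. We steer two orbits by short jumps along unstable leaves. If the sums were unbounded, two nearby orbits could separate, collect different sums, and then be brought onto a common stable leaf at bounded cost. Repeating this makes the sums grow linearly, which is impossible for a function with zero averages.

In Section~\ref{sec:nonmin}, we treat the opposite case. We show that a proper invariant lamination forces short center curves to grow. A counting argument makes the growth exponential along some orbits, and we obtain a hyperbolic periodic orbit whose strong stable or strong unstable leaves are dense.

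In Section~\ref{sec:saddle}, we show that periodic data are a complete obstruction once such an orbit exists. The main theorems are proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Partial hyperbolicity}

\begin{defi}
A $C^1$ diffeomorphism $f:M\to M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, a Riemannian metric and $\lambda\in(0,1)$ such that
\begin{equation}\label{ph}
\|Df\,v^s\|\le\lambda\min\{1,\|Df\,v^c\|\},\qquad \max\{1,\|Df\,v^c\|\}\le\lambda\|Df\,v^u\|
\end{equation}
for all $x\in M$ and all unit vectors $v^*\in E^*(x)$.
\end{defi}

By \cite{Go}, it is equivalent to require \eqref{ph} for some iterate of $f$. From now on $f$ is partially hyperbolic. For $v=v^s+v^c+v^u$ we write $|v|=\max\{\|v^s\|,\|v^c\|,\|v^u\|\}$. This norm is uniformly equivalent to the Riemannian one.

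The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\W^s$ and $\W^u$, whose local leaves vary continuously in the $C^1$ topology \cite{BP,HPS}. For $*=s,u$, let $\W^*_R(x)$ be the closed ball of radius $R$ about $x$ in the leaf $\W^*(x)$. It depends continuously on $x$ in the Hausdorff metric, and
\[
f(\W^s_R(x))\subset\W^s_{\lambda R}(fx),\qquad f^{-1}(\W^u_R(x))\subset\W^u_{\lambda R}(f^{-1}x).
\]
For $A\subset M$, we denote by $\W^*(A)$ and $\W^*_R(A)$ the unions of these sets over $x\in A$. The set $A$ is \emph{$*$-saturated} if $\W^*(A)=A$. The closure of a saturated set is saturated, and $\W^*(A)$ is open when $A$ is open.

When $\dim E^c=1$, we put
\[
J(x)=\|Df|_{E^c(x)}\|,\qquad J_n(x)=\|Df^n|_{E^c(x)}\|.
\]
The \emph{center exponent} of an invariant measure $\mu$ is $\int\log J\,d\mu$. A \emph{center curve} is a $C^1$ immersed arc tangent to $E^c$. By Peano's theorem, every point is the midpoint of a center curve of any given small length.

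\subsection{Accessibility, transitivity and minimality}

The diffeomorphism $f$ is \emph{accessible} if for all $x,y\in M$ there are points $x=x_0,\dots,x_k=y$ with $x_{i+1}\in\W^s(x_i)\cup\W^u(x_i)$. It is \emph{transitive} if some forward orbit is dense. In that case the sets $T^+$ and $T^-$ of points with dense forward orbit and dense backward orbit are residual and invariant. The set $T^+$ is $s$-saturated and $T^-$ is $u$-saturated. An accessible $f$ without wandering points is transitive \cite{Br}.

\begin{defi}
The foliation $\W^*$ is \emph{$f$-minimal} if $M$ is the only non-empty compact $f$-invariant $*$-saturated set.
\end{defi}

\begin{lem}\label{hit}
Suppose that $\W^u$ is $f$-minimal, and let $V$ be a non-empty open set. There is $N$ such that for every $x\in M$, the set $f^n(\W^u_1(x))$ meets $V$ for some $1\le n\le N$.
\end{lem}

\begin{proof}
Let $\omega(x)$ be the $\omega$-limit set of $x$. The set $\W^u(\omega(x))$ is invariant and $u$-saturated, hence dense. So $\W^u_R(z)$ meets $V$ for some $z\in\omega(x)$ and $R>0$. If $n$ is large and $f^nx$ is close to $z$, then $f^n(\W^u_1(x))\supset\W^u_R(f^nx)$ meets $V$. For fixed $n$, the condition that $f^n(\W^u_1(x))$ meets $V$ is open in $x$. We conclude by compactness.
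\end{proof}

\subsection{Holonomies of a cocycle}

Let $\varphi$ be H\"older, and write $S_n\varphi=\sum_{k=0}^{n-1}\varphi\circ f^k$. Following \cite{KK}, define
\begin{align*}
P^s(x,y)&=\sum_{n\ge0}\big(\varphi(f^nx)-\varphi(f^ny)\big)&&\text{for }y\in\W^s(x),\\
P^u(x,y)&=\sum_{n\ge1}\big(\varphi(f^{-n}y)-\varphi(f^{-n}x)\big)&&\text{for }y\in\W^u(x).
\end{align*}
On the compact set $\{(x,y):y\in\W^*_R(x)\}$ the series is dominated by a geometric one, so $P^*$ is bounded and uniformly continuous there. Within a leaf we have $P^*(x,z)=P^*(x,y)+P^*(y,z)$ and
\begin{equation}\label{equiv}
P^*(f^nx,f^ny)=P^*(x,y)+S_n\varphi(y)-S_n\varphi(x).
\end{equation}

Limits of the uniform measures on longer and longer orbit segments are invariant. Therefore, if $\varphi$ has zero averages, then
\begin{equation}\label{sublin}
\max_{k\le n}\|S_k\varphi\|_{\infty}=o(n).
\end{equation}

\subsection{Local geometry of the strong foliations}

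Suppose that $\dim E^c=1$. Then an unstable plaque passes above, below or through a nearby stable plaque. The next lemma makes this precise.

\begin{lem}\label{local}
There are constants $K\ge1$ and $\epsilon_0,\delta_0>0$ with $4K\delta_0\le\epsilon_0\le1$, and for each $p\in M$ a continuous function $h_p$ on $B(p,\delta_0)\times B(p,\delta_0)$, with the following properties. Write $x\sim y$ if $\W^u_{\epsilon_0}(x)\cap\W^s_{\epsilon_0}(y)\neq\varnothing$.
\begin{enumerate}
\item For $x,y\in B(p,\delta_0)$, we have $x\sim y$ if and only if $h_p(x,y)=0$. In this case $\W^u_{Kd}(x)$ meets $\W^s_{Kd}(y)$, where $d=d(x,y)$.
\item If $h_p(x,y)=0$, then $h_p(x,\cdot)$ takes both signs in every neighborhood of $y$.
\item Let $\gamma$ be a center curve of length $2\ell<2\delta_0$, and let $z$ be within $\ell/K$ of its midpoint. Then there are $w,w'\in\gamma$ such that $\W^u_{K\ell}(w)$ meets $\W^s_{K\ell}(z)$ and $\W^s_{K\ell}(w')$ meets $\W^u_{K\ell}(z)$.
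\end{enumerate}
\end{lem}

\begin{proof}
Use $\exp_p$ to identify a neighborhood of $p$ with the box $\{v\in T_pM:|v|\le\rho\}$, and identify $E^c(p)$ with $\R$. Choose $\rho$, independently of $p$, so small that throughout the box each $E^*$ is the graph of a linear map of norm at most $1/100$ defined on $E^*(p)$.

For $|x|,|y|\le\rho/2$, the unstable plaque of $x$ and the stable plaque of $y$ in the box are graphs of $\frac1{100}$-Lipschitz maps over the $\rho$-balls of $E^u(p)$ and $E^s(p)$. By the contraction principle, there is a unique pair of points, $a$ on the first plaque and $b$ on the second, with $a^s=b^s$ and $a^u=b^u$. They depend continuously on $(x,y)$, and $|a-x|,|b-y|\le2|x-y|$. Put $h_p(x,y)=b^c-a^c$. This function vanishes exactly when the plaques meet, and
\begin{equation}\label{hest}
|h_p(x,y)-(y^c-x^c)|\le|x-y|/25.
\end{equation}

Choose $\epsilon_0$ so small that every $x\in B(p,\epsilon_0)$ has $|x|\le\rho/20$, and $\W^*_{\epsilon_0}(x)$ lies in the corresponding plaque. Distances in the chart, in $M$ and in the plaques are uniformly comparable. Hence (1) holds if $K$ is large and $4K\delta_0\le\epsilon_0$.

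For (2), translate the common point $a=b$ by a small amount $\tau$ in the center coordinate. The stable plaque of the new point contains a point $y_\tau$ that tends to $y$ as $\tau\to0$, and $h_p(x,y_\tau)=\tau$.

For (3), let $p$ be the midpoint of $\gamma$. Its endpoints $e_\pm$ have center coordinates of opposite signs, and $|e_\pm|=|e_\pm^c|$ is comparable to $\ell$. If $K$ is large, then $|z|\le|e_\pm|/2$. By \eqref{hest}, both $h_p(\cdot,z)$ and $h_p(z,\cdot)$ change sign along $\gamma$. Take $w$ and $w'$ to be zeros of these functions. The intersection points are at leafwise distance $O(\ell)$, which gives (3) for $K$ large.
\end{proof}

\subsection{Two closing lemmas}

We write $\Orb(p)$ for the orbit of $p$. The \emph{homoclinic class} of a hyperbolic periodic orbit is the closure of the set of transverse intersections of its stable and unstable manifolds. Hyperbolic periodic points are dense in it.

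\begin{thm}[Anosov closing lemma, {\cite[Section 6.4]{KH}}]\label{anosov}
Let $H$ be a compact hyperbolic set of a $C^1$ diffeomorphism $f$. There are $C,\epsilon>0$ and $\kappa\in(0,1)$ with the following property. If $x\in H$, $n\ge1$ and $d(x,f^nx)<\epsilon$, then there is a hyperbolic periodic point $q=f^nq$ such that
\[
d(f^kq,f^kx)\le C\kappa^{\min\{k,n-k\}}d(x,f^nx),\qquad 0\le k\le n.
\]
\end{thm}

\begin{thm}[{\cite[Proposition 1.4]{Cr}}]\label{closing}
Let $\nu$ be an ergodic hyperbolic measure of a $C^1$ diffeomorphism, whose Oseledets splitting into stable and unstable spaces is dominated. Then $\operatorname{supp}\nu$ is a Hausdorff limit of hyperbolic periodic orbits with the same stable dimension as $\nu$.
\end{thm}

When $\dim E^c=1$, Theorem~\ref{closing} applies to every ergodic measure with non-zero center exponent.

\section{Bounded sums on an open set give a coboundary}\label{sec:bounded}

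Theorems~\ref{main} and~\ref{per} will both be reduced to the following criterion, in which $\dim E^c$ is arbitrary. The proof is a topological version of the holonomy invariance argument of \cite{ASV,Wil}.

\begin{prop}\label{bounded}
Let $f$ be transitive and accessible, and let $\varphi$ be H\"older. Suppose that there are $x_0\in T^+$ and a non-empty open set $V$ such that
\[
\sup\{|S_n\varphi(x_0)|:n\ge0,\ f^nx_0\in V\}<\infty.
\]
Then $\varphi$ is a coboundary.
\end{prop}

\begin{proof}
\textbf{Step 1:} We construct a solution on an open dense set.

Let $\Omega\subset M\times\R$ be the $\omega$-limit set of $(x_0,0)$ under the homeomorphism $(x,t)\mapsto(fx,t+\varphi(x))$. It is closed and invariant. Its fibers $\Omega_x$ over $V$ are non-empty and uniformly bounded. By invariance, they are non-empty and locally uniformly bounded over the open set $O=\bigcup_{n\in\Z}f^n(V)$, which contains $T^+\cup T^-$. Thus $\psi(x)=\max\Omega_x$ is an upper semicontinuous solution of \eqref{coh} on $O$. By Baire's theorem it has a point of continuity $z\in O$.

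\textbf{Step 2:} We show that $\psi$ is invariant under holonomy on $T^\pm$.

The oscillation of $\psi$ at $x$ is an upper semicontinuous function of $x\in O$. It is $f$-invariant because $\varphi$ is continuous, and it vanishes at $z$. Hence $\psi$ is continuous at every point of $T^+\cup T^-$.

Let $x\in T^+$ and $y\in\W^s(x)$, and choose $n_j\to\infty$ with $f^{n_j}x\to z$. Then $\psi(f^{n_j}y)-\psi(f^{n_j}x)\to0$. By \eqref{coh}, this means that
\begin{equation}\label{holinv}
\psi(y)-\psi(x)=P^s(x,y).
\end{equation}
In the same way, $\psi(y)-\psi(x)=P^u(x,y)$ for $x\in T^-$ and $y\in\W^u(x)$.

\textbf{Step 3:} We extend $\psi$ to $M$.

Let $T=T^+\cap T^-$. For $x\in M$, let $\Gamma_x\subset[-\infty,\infty]$ be the set of limits of $\psi(x_j)$ along sequences $x_j\in T$ that tend to $x$. Since $T$ is dense and $\psi$ is continuous at the points of $T^\pm$, sequences in $T^+$ or in $T^-$ give the same set.

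Let $y\in\W^s_R(x)$. Given $x_j\to x$ with $x_j\in T$, choose $y_j\in\W^s_R(x_j)\subset T^+$ with $y_j\to y$. Passing to the limit in \eqref{holinv} gives $\Gamma_x+P^s(x,y)\subset\Gamma_y$, and equality holds by symmetry. The same is true along unstable leaves. Since $\Gamma_z=\{\psi(z)\}$, accessibility implies that every $\Gamma_x$ consists of one real number. Therefore $\psi|_T$ extends continuously to $M$, and the extension solves \eqref{coh}.
\end{proof}

\section{Zero averages suffice in the minimal case}\label{sec:min}

In this section, we prove Theorem~\ref{main} under an additional assumption.

\begin{prop}\label{minimal}
Let $f$ be as in Theorem~\ref{main}, and suppose that $\W^u$ is $f$-minimal. Then every H\"older function with zero averages is a coboundary.
\end{prop}

The geometric input is the following lemma, whose proof is given in Section~\ref{pfcross}.

\begin{lem}\label{cross}
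Let $f$ be accessible with $\dim E^c=1$. There are non-empty open sets $V_1,V_2$ such that for all $x_1\in V_1$ and $x_2\in V_2$ one can find
\[
z_1\in\W^u_1(x_1)\quad\text{and}\quad z_2\in\W^u_1(x_2)\quad\text{with}\quad z_2\in\W^s_1(z_1).
\]
\end{lem}

\subsection{Steering a pair of orbits}

Let $\varphi$ be H\"older with zero averages. We call $t$ the \emph{height} of a point $(x,t)\in M\times\R$. A \emph{move} is a transition
\[
(x,t)\mapsto\big(fy,\ t+P^u(x,y)+\varphi(y)\big),\qquad y\in\W^u_1(x).
\]
In words, we jump from $x$ to $y$ and then iterate once. The choice $y=x$ is allowed.

\begin{lem}\label{moves}
A sequence of at most $n$ moves changes the height by $o(n)$, uniformly in the sequence.
\end{lem}

\begin{proof}
We claim that $k$ moves starting at $(x,t)$ end at a point
\[
\big(f^ky_k,\ t+P^u(x,y_k)+S_k\varphi(y_k)\big),\qquad y_k\in\W^u_{1+\lambda+\dots+\lambda^{k-1}}(x).
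\]
This is the definition for $k=1$. If the next jump is to $w\in\W^u_1(f^ky_k)$, put $y_{k+1}=f^{-k}w\in\W^u_{\lambda^k}(y_k)$, and the claim for $k+1$ follows from \eqref{equiv}. The terms $P^u(x,y_k)$ are uniformly bounded, so the lemma follows from \eqref{sublin}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{minimal}]
Take $V_1,V_2$ from Lemma~\ref{cross}, and fix $x_0\in T^+$. Let $C_0$ bound the sum of the absolute values of the terms of $P^*(x,y)$ for $y\in\W^*_1(x)$ and $*=s,u$. We claim that
\begin{equation}\label{claim}
|S_{n_2}\varphi(x_0)-S_{n_1}\varphi(x_0)|\le3C_0+2
\end{equation}
whenever $n_1,n_2\ge0$, $f^{n_1}x_0\in V_1$ and $f^{n_2}x_0\in V_2$. Fixing one such $n_2$, we can then apply Proposition~\ref{bounded} with $V=V_1$.

Suppose that \eqref{claim} fails. The conclusion of Lemma~\ref{cross} is symmetric in $V_1$ and $V_2$, so we may assume that the difference is positive. There is then an open ball $B$ about $x_0$ such that $f^{n_i}(B)\subset V_i$ and
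\begin{equation}\label{gain}
S_{n_2}\varphi(x_2)-S_{n_1}\varphi(x_1)>3C_0+2\qquad\text{for all }x_1,x_2\in B.
\end{equation}

Let $N$ be given by Lemma~\ref{hit} for the concentric ball of half the radius. The maps $w\mapsto\W^u_1(w)$, $P^u$, $f^n$ and $S_n\varphi$, for $n\le N$, are uniformly continuous. Hence there is $\eta>0$ with the following property. If $d(w_1,w_2)<\eta$, then there are $1\le n\le N$ and $y_i\in\W^u_1(w_i)$ such that $f^ny_1,f^ny_2\in B$ and
\begin{equation}\label{return}
\big|P^u(w_2,y_2)+S_n\varphi(y_2)-P^u(w_1,y_1)-S_n\varphi(y_1)\big|\le1.
\end{equation}
Finally, choose $m\ge1$ with $\lambda^m<\eta$.

Start with two points $(x_1,t_1),(x_2,t_2)\in B\times\R$. We apply moves to them in three stages, and follow the difference $t_2-t_1$ of their heights.
\begin{enumerate}
\item Iterate the $i$-th point $n_i$ times without jumping. It arrives over $V_i$. By \eqref{gain}, the difference increases by more than $3C_0+2$.
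\item Jump to the points $z_1,z_2$ given by Lemma~\ref{cross}, and iterate each $m$ times. Each jump changes the difference by at most $C_0$, and $|S_m\varphi(z_2)-S_m\varphi(z_1)|\le C_0$. The base points are now at distance at most $\lambda^m<\eta$.
\item Return both points to $B\times\R$ as in \eqref{return}. The difference changes by at most $1$.
\end{enumerate}
Both points are again in $B\times\R$, and the difference of heights has increased by at least $1$. Each point has made at most $L=n_1+n_2+m+N$ moves. After $k$ rounds the difference has increased by at least $k$, while each point has made at most $kL$ moves. This contradicts Lemma~\ref{moves}.
\end{proof}

\subsection{Proof of Lemma~\ref{cross}}\label{pfcross}

We use the notation of Lemma~\ref{local}, and put $\delta_1=\delta_0/3$. Consider the implication
\begin{equation}\label{ji}
x\sim y,\quad d(x,y)\le\delta_1,\quad y'\in\W^*_{\delta_1}(y)\quad\Longrightarrow\quad x\sim y'.
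\end{equation}
For $*=s$ it always holds, by Lemma~\ref{local}(1). For $*=u$ it says that $\W^s$ and $\W^u$ are jointly integrable. This is known to contradict accessibility \cite{Di,RRU08}, and we include the short argument.

Suppose that \eqref{ji} holds for $*=u$. Put $\delta=\delta_1/(6K)$ and
\[
\Sigma(x)=\{y:\ d(x,y)\le2\delta,\ x\sim y\}.
\]
This set contains $x$, and it is closed and nowhere dense by Lemma~\ref{local}(1),(2). Let $y_1,y\in\Sigma(x)$. There are $a_1,a\in\W^u_{2K\delta}(x)$ with $a_1\in\W^s_{2K\delta}(y_1)$ and $a\in\W^s_{2K\delta}(y)$. Clearly $y_1\sim a_1$. Applying \eqref{ji} twice, we get $y_1\sim a$ and then $y_1\sim y$. If moreover $d(y_1,y)\le\delta$, one more application gives
\[
\W^s_\delta(y)\cup\W^u_\delta(y)\subset\Sigma(y_1).
\]
Construct inductively a non-empty countable set $D$ that contains a dense subset of $\Sigma(x)$ for every $x\in D$. By the last inclusion, the meager set $\bigcup_{x\in D}\Sigma(x)$ is both $s$-saturated and $u$-saturated. This contradicts accessibility.

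Hence there are $x,y$ with $d(x,y)\le\delta_1$, and $y'\in\W^u_{\delta_1}(y)$, such that $h_x(x,y)=0$ and $h_x(x,y')\neq0$. By Lemma~\ref{local}(2), there are points $\bar y$ arbitrarily close to $y$ at which $h_x(x,\cdot)$ has the sign opposite to that of $h_x(x,y')$. For such a point close enough to $y$, the set $\W^u_{\delta_1}(\bar y)$ lies in $B(x,\delta_0)$ and passes near $y'$, so $h_x(x,\cdot)$ takes both signs on it.

By continuity, there are neighborhoods $V_1$ of $x$ and $V_2$ of $\bar y$ such that, for $x_1\in V_1$ and $x_2\in V_2$, the function $h_x(x_1,\cdot)$ takes both signs on the connected set $\W^u_{\delta_1}(x_2)\subset B(x,\delta_0)$. Let $z_2$ be a zero of this function in that set, and take $z_1\in\W^u_{\epsilon_0}(x_1)\cap\W^s_{\epsilon_0}(z_2)$. \qed

\section{Existence of hyperbolic periodic orbits in the non-minimal case}\label{sec:nonmin}

\begin{defi}
A hyperbolic periodic point $p$ is \emph{$s$-dense} if its stable space is $E^s(p)$ and $\W^s(\Orb(p))$ is dense in $M$.
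\end{defi}

The goal of this section is the following.

\begin{prop}\label{nonminimal}
Let $f$ be as in Theorem~\ref{main}. If one of $\W^s$ and $\W^u$ is not $f$-minimal, then $f$ or $f^{-1}$ has an $s$-dense periodic point.
\end{prop}

We keep the assumptions of Proposition~\ref{nonminimal} throughout the section.

\subsection{Choice of the lamination}

\begin{lem}\label{lamination}
After possibly replacing $f$ by $f^{-1}$, there is a compact invariant $u$-saturated set $\Lambda\neq M$ such that $\W^s(\Lambda)$ is dense.
\end{lem}

\begin{proof}
We may assume that there is a non-empty compact invariant $u$-saturated set $\Lambda_0\neq M$. Let $\Lambda_{j+1}$ be the closure of $\W^s(\Lambda_j)$ for even $j$, and the closure of $\W^u(\Lambda_j)$ for odd $j$. These sets are compact and invariant, and by accessibility their union is $M$. By Baire's theorem one of them has interior, and by transitivity it equals $M$. Let $\Lambda=\Lambda_j$ be the last one that differs from $M$, and replace $f$ by $f^{-1}$ if $j$ is odd.
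\end{proof}

We fix such a set $\Lambda$. Let $K$ be the constant of Lemma~\ref{local}. The letter $r$ denotes a positive number so small that
\begin{itemize}
\item $r<\delta_0$;
\item $J(y)\ge\lambda^{1/2}J(x)$ whenever $d(x,y)\le2r$;
\item the closed $(K+2)r$-neighborhood of $\Lambda$ is not all of $M$.
\end{itemize}
Further smallness conditions will be imposed in Section~\ref{count}.

\subsection{Growth of center curves}

\begin{lem}\label{grow}
Every non-empty open set $U$ contains arbitrarily short center curves that have a forward iterate of length at least $2r$.
\end{lem}

\begin{proof}
Suppose not, and take $x\in U\cap\W^s(\Lambda)$. There is then $\delta>0$ such that every $y$ near $x$ is the midpoint of a center curve $\gamma_y$ of length $2\delta$ whose forward iterates all have length less than $2r$. By the choice of $r$, each of the two arcs into which $f^ky$ divides $f^k(\gamma_y)$ has length at least $\delta\lambda^{k/2}J_k(y)$.

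Join $x$ to $\Lambda$ by a path in $\W^s(x)$. The lengths of its iterates tend to $0$. By \eqref{ph}, for large $k$ we have $\|Df|_{E^s}\|\le\lambda^{3/4}J(f^kx)$ along the $k$-th iterate. Therefore
\[
d(f^kx,\Lambda)\le C\lambda^{3k/4}J_k(x)
\]
with $C$ independent of $k$. Fix $k$ so large that $d(f^kx,\Lambda)<\ell/K$, where $\ell=\frac12\delta\lambda^{k/2}J_k(x)$.

Now choose $y\in T^+$ so close to $x$ that $J_k(y)\ge J_k(x)/2$ and $d(f^ky,\Lambda)<\ell/K$. The curve $f^k(\gamma_y)$ contains an arc of length $2\ell$ with midpoint $f^ky$, and in particular $\ell<r$. Since $\Lambda$ is $u$-saturated, Lemma~\ref{local}(3) gives $w'\in f^k(\gamma_y)$ such that $\W^s_{K\ell}(w')$ meets $\Lambda$. It follows that $d(f^ny,\Lambda)\le(K+2)r$ for all $n\ge k$. This is impossible, because the forward orbit of $y$ is dense.
\end{proof}

A center curve of definite length allows us to pull back all the stable leaves through a ball.

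\begin{defi}
Let $U,B\subset M$. A \emph{branch} from $U$ to $B$ is a pair $(y,n)$, with $y\in M$ and $n\ge1$, such that for every $z\in B$ there is $z'\in U$ with
\begin{equation}\label{branchdef}
f^nz'\in\W^s_{Kr}(z),\qquad d(f^kz',f^ky)\le(K+2)r\quad\text{for }0\le k\le n.
\end{equation}
\end{defi}

\begin{lem}\label{branch}
There is an open ball $B=B(o,r/(2K))$ such that every non-empty open set admits a branch to $B$.
\end{lem}

\begin{proof}
Fix $x\in T^-$. By Lemma~\ref{grow}, there are center curves $\gamma_j$ that converge to $x$, have lengths tending to $0$, and have an iterate of length at least $2r$. Let $n_j$ be the first time at which this length is reached. Then $n_j\to\infty$. After shortening $\gamma_j$, we may assume that $f^{n_j}(\gamma_j)$ has length exactly $2r$. Let $y_j\in\gamma_j$ be the point that is sent to its midpoint. Passing to a subsequence, we may assume that $f^{n_j}y_j$ converges to a point $o$.

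Let $z\in B$. For large $j$, independently of $z$, Lemma~\ref{local}(3) gives a point $z_j$ such that
\[
f^{n_j}z_j\in\W^u_{Kr}\big(f^{n_j}(\gamma_j)\big)\cap\W^s_{Kr}(z).
\]
For $0\le k\le n_j$, the point $f^kz_j$ is within $\lambda^{n_j-k}Kr$ of the curve $f^k(\gamma_j)$, whose length is at most $2r$. Hence $d(f^kz_j,f^ky_j)\le(K+2)r$. Moreover, $z_j\to x$ uniformly in $z$.

Given a non-empty open set $U$, choose $m\ge0$ with $f^{-m}x\in U$. For large $j$, the pair $(f^{-m}y_j,n_j+m)$ is a branch from $U$ to $B$, with $z'=f^{-m}z_j$.
\end{proof}

\subsection{From growth to a positive exponent}\label{count}

Lemma~\ref{grow} gives no rate of growth. To obtain one, we compose two branches that start at different positions on a center curve. This produces exponentially many orbits that separate along the center.

For nearby points write $v(x,x')=\exp_x^{-1}(x')$. Since $f$ is $C^1$,
\begin{equation}\label{lin}
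v(fx,fx')=Df(x)\,v(x,x')+o(|v(x,x')|)
\end{equation}
uniformly in $x$. Call a vector $v$ \emph{$u$-dominant} if $|v|=\|v^u\|$. For such $v\in T_xM$, the unstable component of $Df\,v$ has norm at least $\lambda^{-1}J(x)|v|$, and the other two have norm at most $J(x)|v|$. So there is $\rho_1>0$ such that
\begin{equation}\label{cone}
d(x,x')\le\rho_1,\ \ v(x,x')\text{ $u$-dominant}\ \Longrightarrow\ v(fx,fx')\text{ $u$-dominant}.
\end{equation}
Put $K_1=K/(1-\lambda)$ and $K_2=K_1+K+2$. These constants do not depend on $r$.

\begin{lem}\label{sep}
The following holds for all sufficiently small $r$. Let $a_0,a_1$ be the endpoints, in either order, of a center curve of length $r/(4K)$, and let $x_i\in\W^s_{K_1r}(B(a_i,r^2))$ for $i=0,1$. Then $v=v(x_0,x_1)$ is not $u$-dominant, and $|v|\ge r/(8K)$.
\end{lem}

\begin{proof}
The points $x_0$ and $x_1$ are joined by a path made of two stable arcs of length $O(r)$, two arcs of length at most $r^2$, and the center curve. Read this path in the chart $\exp_{x_0}$. Along it, the metric and the three bundles differ from those at $x_0$ by $o(1)$ as $r\to0$, uniformly in all the choices. Integrating the velocity, we get $\|v^c\|=r/(4K)+o(r)$ and $\|v^u\|=o(r)$.
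\end{proof}

We now fix $r$ so small that, in addition, Lemma~\ref{sep} applies, $2K_2r\le\rho_1$ and $r<1/(4K)$. Take $B$ from Lemma~\ref{branch}. The set
\[
G=\bigcup_{n\in\Z}f^n(\W^s(B))
\]
is open.

\begin{lem}\label{exponent}
There is an ergodic measure with positive center exponent whose support is contained in $G$.
\end{lem}

\begin{proof}
\textbf{Step 1:} We attach an orbit segment to every finite word.

Let $a_0=o$ and $a_1$ be the endpoints of a center curve of length $r/(4K)$, and let $U_i=B(a_i,r^2)$. The closures of $U_0$ and $U_1$ lie in $B$. Choose branches $(y_i,n_i)$ from $U_i$ to $B$, and let $N=\max\{n_0,n_1\}$.

Let $w=w_1\dots w_m\in\{0,1\}^m$, and put $t_0=0$ and $t_j=n_{w_1}+\dots+n_{w_j}$. Set $z_m=o$. Given $z_j\in B$, let $z_{j-1}\in U_{w_j}$ be a point provided by \eqref{branchdef} for the branch with index $w_j$. Put $x_w=z_0$. Since $\lambda K_1+K=K_1$, induction on $j$ gives
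\begin{equation}\label{shadow1}
f^{t_j}x_w\in\W^s_{K_1r}(z_j)\subset\W^s_{K_1r}(U_{w_{j+1}}),\qquad 0\le j<m.
\end{equation}
Together with \eqref{branchdef}, this yields
\begin{equation}\label{shadow2}
d(f^{t_j+k}x_w,f^ky_{w_{j+1}})\le K_2r,\qquad 0\le j<m,\quad 0\le k\le n_{w_{j+1}}.
\end{equation}

\textbf{Step 2:} We show that two such orbits separate no faster than the center expands.

Let $w\neq w'$ have length $m$, and suppose that they first differ at the letter with index $j+1$. Put $t=t_j\le Nm$, which is the same for both words, and $v_k=v(f^kx_w,f^kx_{w'})$ for $0\le k\le t$. By \eqref{shadow2}, we have $d(f^kx_w,f^kx_{w'})\le2K_2r\le\rho_1$ for $0\le k<t$. By \eqref{shadow1} and Lemma~\ref{sep}, the vector $v_t$ is not $u$-dominant and $|v_t|\ge r/(8K)$. It follows from \eqref{cone} that none of $v_0,\dots,v_t$ is $u$-dominant. Thus $|v_k|=\max\{\|v_k^s\|,\|v_k^c\|\}$.

Fix $\epsilon>0$ with
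\begin{equation}\label{eps}
e^{2\epsilon N\dim M}<2.
\end{equation}
By \eqref{ph} and \eqref{lin}, there is $\eta\in(0,r/(8K))$, independent of the words, such that
\begin{equation}\label{step}
k<t,\quad|v_k|\le\eta\quad\Longrightarrow\quad|v_{k+1}|\le e^\epsilon J(f^kx_w)\,|v_k|.
\end{equation}

\textbf{Step 3:} We count the words.

Suppose that there is $C\ge1$ such that $J_k(x_w)\le Ce^{\epsilon k}$ for all $m$, all $w\in\{0,1\}^m$ and all $0\le k\le t_m$. If $|v_0|\le C^{-1}\eta e^{-2\epsilon Nm}$ in Step 2, then \eqref{step} gives inductively
\[
|v_k|\le e^{\epsilon k}J_k(x_w)|v_0|\le\eta,\qquad 0\le k\le t.
\]
This contradicts $|v_t|\ge r/(8K)$. So the $2^m$ points $x_w$ are at mutual distances at least a constant times $e^{-2\epsilon Nm}$. Comparing volumes, we get $2^m=O(e^{2\epsilon Nm\dim M})$, which contradicts \eqref{eps}.

Hence, for every $i\ge1$, there are a word $w^i$ and a time $k_i$, not exceeding the final time of that word, with $J_{k_i}(x_{w^i})>ie^{\epsilon k_i}$. Necessarily $k_i\to\infty$. Let $\mu$ be a weak limit point of the uniform measures on the segments $x_{w^i},\dots,f^{k_i-1}x_{w^i}$. It is invariant, and $\int\log J\,d\mu\ge\epsilon$. By \eqref{shadow1}, these segments lie in the compact set
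\[
Y=\bigcup_{0\le k<N}f^k\big(\W^s_{K_1r}(\overline{U_0\cup U_1})\big)\subset G.
\]
So $\mu(Y)=1$, and some ergodic component of $\mu$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nonminimal}]
By Lemma~\ref{exponent} and Theorem~\ref{closing}, the open set $G$ contains a hyperbolic periodic point $p$ with stable space $E^s(p)$. After replacing $p$ by an iterate, the leaf $\W^s(p)$ contains a point $z\in B$. By Lemma~\ref{branch}, every non-empty open set contains a point with a forward iterate in $\W^s(z)=\W^s(p)$. Therefore $\W^s(\Orb(p))$ is dense.
\end{proof}

\section{Periodic data suffice in the presence of an $s$-dense point}\label{sec:saddle}

In this section $\dim E^c$ is arbitrary. We follow Liv\v{s}ic's argument \cite{Liv}, using the dense stable leaves in place of a dense orbit. This way, only homoclinic orbits have to be closed up.

\begin{prop}\label{saddle}
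Let $f$ be transitive and accessible, and let $p$ be an $s$-dense periodic point. Then the homoclinic class of $\Orb(p)$ is $M$. Moreover, a H\"older function $\varphi$ whose sum over every hyperbolic periodic orbit vanishes is a coboundary.
\end{prop}

\begin{proof}
Let $X=\W^s(\Orb(p))$, and let $D$ be a local unstable manifold of $p$. It is a $C^1$ disk tangent to $E^c\oplus E^u$ at $p$. We take it so small that it is everywhere transverse to $E^s$, and that $d(f^{-n}y,f^{-n}p)$ decays exponentially, uniformly in $y\in D$. There is an open neighborhood $V$ of $p$ such that $\W^s_1(x)$ meets $D$ for every $x\in V$. Each point of $X\cap D$ is a transverse intersection of the stable and unstable manifolds of $\Orb(p)$.

\textbf{Step 1:} We show that the homoclinic class is $M$.

Let $x\in T^-$, and choose a large $n$ with $f^{-n}x\in V$. There are points $x'\in X$ arbitrarily close to $x$ with $f^{-n}x'\in V$. If $y\in\W^s_1(f^{-n}x')\cap D$, then $f^ny$ belongs to the homoclinic class and lies within $\lambda^n$ of $x'$. The class is closed, so it contains $T^-$ and equals $M$.

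\textbf{Step 2:} We solve the equation on $X$.

Since the sum of $\varphi$ over $\Orb(p)$ vanishes, the formula
\[
\psi(x)=S_i\varphi(p)+P^s(f^ip,x),\qquad x\in\W^s(f^ip),\quad i\ge0,
\]
defines a function on $X$. By \eqref{equiv}, it satisfies \eqref{coh} there.

\textbf{Step 3:} We show that $\psi$ is bounded on $X\cap V$.

Let $y\in X\cap D$. By transversality, $\Orb(p)\cup\Orb(y)$ is a compact hyperbolic set. Let $a\to\infty$ along the multiples of the period of $p$, and let $b\to\infty$ along the residue class for which $f^by\to p$. Then $d(f^{-a}y,f^by)\to0$. Compare the orbit segment from $f^{-a}y$ to $f^by$ with the periodic orbit given by Theorem~\ref{anosov}. As $\varphi$ is H\"older and has zero sum on that orbit,
\[
\psi(f^by)-\psi(f^{-a}y)=S_{a+b}\varphi(f^{-a}y)\to0.
\]
Also $\psi(f^by)=P^s(p,f^by)\to0$. Hence $\psi(f^{-a}y)\to0$, and
\[
\psi(y)=\lim_{a}S_a\varphi(f^{-a}y)=\sum_{n\ge1}\big(\varphi(f^{-n}y)-\varphi(f^{-n}p)\big).
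\]
The constants in the closing lemma depend on $y$, but the last series is bounded uniformly in $y\in D$. For $x\in X\cap V$, choose $y\in\W^s_1(x)\cap D$. Then $\psi(x)=\psi(y)+P^s(y,x)$. Thus $|\psi|\le C$ on $X\cap V$ for some constant $C$.

Finally, take $x_0\in T^+\cap V$. If $f^nx_0\in V$, then $x_0$ is a limit of points $x\in X\cap V\cap f^{-n}(V)$, and these satisfy $|S_n\varphi(x)|=|\psi(f^nx)-\psi(x)|\le2C$. So $|S_n\varphi(x_0)|\le2C$, and Proposition~\ref{bounded} shows that $\varphi$ is a coboundary.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

The diffeomorphisms $f$ and $f^{-1}$ have the same coboundaries, hyperbolic periodic orbits and homoclinic classes. We may therefore replace $f$ by $f^{-1}$ when convenient.

\begin{proof}[Proof of Theorem~\ref{per}]
By Proposition~\ref{saddle}, it is enough to find an $s$-dense periodic point for $f$ or $f^{-1}$. If one of the strong foliations is not $f$-minimal, Proposition~\ref{nonminimal} provides one. If both are $f$-minimal, let $p$ be any hyperbolic periodic point. After possibly replacing $f$ by $f^{-1}$, its center exponent is positive. The set $\W^s(\Orb(p))$ is invariant and $s$-saturated, hence dense.
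\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A coboundary clearly has zero averages. Conversely, let $\varphi$ be H\"older with zero averages. If $\W^u$ is $f$-minimal, we apply Proposition~\ref{minimal}. Otherwise $f$ has a hyperbolic periodic orbit by Proposition~\ref{nonminimal}. Since $\varphi$ has zero periodic data, Theorem~\ref{per} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iso}]
By Theorem~\ref{closing}, every ergodic measure has center exponent zero. Hence $\log J$ has zero averages. Since $f$ is $C^{1+\alpha}$, the bundle $E^c$ is H\"older continuous \cite{BP}, and so is $\log J$. By Theorem~\ref{main}, we have $\log J=\psi\circ f-\psi$ with $\psi$ continuous, and $\psi$ is H\"older by \cite[Theorem A.II]{Wil}. The norm $e^{-\psi(x)}\|v\|$ on $E^c(x)$ is $Df$-invariant.
\end{proof}

\subsection{Applications}

The first application extends the criterion of Liv\v{s}ic and Sinai \cite{LS} for Anosov diffeomorphisms.

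\begin{cor}
Let $f$ be as in Theorem~\ref{main} and of class $C^{1+\alpha}$. Then $f$ preserves a measure with positive continuous density if and only if $\log|\det Df|$ has zero averages. If $f$ has a hyperbolic periodic orbit, this is equivalent to $|\det Df^n(p)|=1$ whenever $f^np=p$.
\end{cor}

\begin{proof}
The measure $e^{-\psi}\,\mathrm{vol}$ is invariant exactly when $\log|\det Df|=\psi\circ f-\psi$. Apply Theorems~\ref{main} and~\ref{per}.
\end{proof}

\begin{cor}
Let $f$ be as in Theorem~\ref{per} and of class $C^{1+\alpha}$. If all hyperbolic periodic orbits have the same center exponent $\chi$, then $f$ is Anosov, and $Df$ multiplies some continuous norm on $E^c$ by $e^\chi$.
\end{cor}

\begin{proof}
We have $\chi\neq0$, and $\log J-\chi$ is a coboundary by Theorem~\ref{per}.
\end{proof}

\begin{cor}
Let $2\le k\le\infty$. Among the volume-preserving partially hyperbolic $C^k$ diffeomorphisms with one-dimensional center, there is a $C^1$-open and $C^k$-dense set for which the conclusions of Theorem~\ref{per} hold.
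\end{cor}

\begin{proof}
In this class, accessibility is $C^1$-open \cite{Di} and $C^k$-dense \cite{RRU08}, and it implies transitivity \cite{Br}. A $C^k$-generic diffeomorphism in the class has periodic points \cite{GS}, and they are hyperbolic since $\dim M\ge3$ \cite{Ro}. Finally, having a hyperbolic periodic orbit is a $C^1$-open condition.
\end{proof}

\end{document}
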